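\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Part}{\mathcal{P}}
\newcommand{\E}{\mathbf{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cross}{cr}

\title{Optimal One-Sided $\eps$-Approximations for Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A multiset $A$ in $\RR^d$ is a \emph{one-sided $\eps$-approximation} of a
finite set $P$ if every convex set that contains an $\alpha$-fraction of $P$
contains at least an $(\alpha-\eps)$-fraction of $A$. Bukh and Nivasch proved
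that the size of $A$ can be bounded in terms of $\eps$ and $d$ alone. Their
bound is a tower of exponentials, and they asked for a reasonable one. We show
that the worst-case size is $\Theta(1/\eps^d)$ in every fixed dimension
$d\ge2$. The upper bound carries the relative crossing numbers of Har-Peled and
Sharir from halfplanes over to arbitrary convex sets, with a new notion of
weight that is attached to a random convex set. The lower bound holds even when
the points of $A$ have arbitrary nonnegative weights.
\end{abstract}

\section{Introduction}

The problem studied in this paper is how to replace a large point set by a
small one without depriving any convex set of its share of the points. For a
finite multiset $X$ in $\RR^d$ and a set $C\subseteq\RR^d$, write
\[
   \overline X(C)=\frac{|X\cap C|}{|X|},
\]
where points are counted with multiplicity. Given $P$, we want a small $A$ for
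which $\overline A(C)$ can stand in for $\overline P(C)$.

When $C$ comes from a family of bounded VC-dimension, such as halfspaces or
balls, a random sample of $O(1/\eps^2)$ points of $P$ is likely to satisfy
$|\overline A(C)-\overline P(C)|\le\eps$ for all $C$ \cite{LLS,Tal}; see
\cite{MV} for a survey. For convex sets, no bound independent of $|P|$ is
possible, even in the plane and even if $A$ may use points outside $P$
\cite{BN}.

\paragraph{Weak nets and one-sided approximations.}
Two weaker requirements can be met. A \emph{weak $\eps$-net} for $P$ is a set
of points of $\RR^d$ that meets every convex $C$ with $\overline P(C)>\eps$. A
\emph{one-sided $\eps$-approximation} for $P$, called a one-sided weak
$\eps$-approximant in \cite{BN}, is a multiset $A$ of points of $\RR^d$ with
\[
   \overline A(C)\ge\overline P(C)-\eps
   \qquad\text{for every convex set }C.
\]
The second requirement implies the first, and is much more demanding. A weak
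net remains one when points are added to it, so it can be assembled from
separate pieces for different kinds of convex sets. In an approximation, every
added point lowers the share of the sets that miss it. Let $g_d(\eps)$ be the
least integer such that every finite $P\subset\RR^d$ has a one-sided
$\eps$-approximation of size at most $g_d(\eps)$.

\paragraph{Known results.}
Weak $\eps$-nets of size polynomial in $1/\eps$ were constructed in every
dimension by Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK}. The size was
reduced to $\eps^{-d}\log^{O(1)}(1/\eps)$ by Chazelle et al.\ \cite{CEG} (see
also \cite{MW}), and to $O(\eps^{-\alpha_d})$, with $\alpha_d<d$ for each
$d\ge2$, by Rubin \cite{Ru1,Ru2}. Bukh, Matou\v{s}ek and Nivasch \cite{BMN}
proved a lower bound of $\Omega(\eps^{-1}\log^{d-1}(1/\eps))$.

That $g_d(\eps)$ is finite is a theorem of Bukh and Nivasch \cite{BN}. Their
proof uses a geometric Ramsey theorem and a regularity lemma for words. It
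bounds $g_d(\eps)$ by a tower of exponentials whose height grows with $d$,
while the lower bound they record is the one inherited from weak nets. They
left open the problem of finding reasonable bounds. We know of no earlier
polynomial upper bound, even for $d=2$.

\paragraph{Our results.}
We determine $g_d(\eps)$ up to a constant factor.

\begin{theorem}\label{thm:main}
For every fixed $d\ge2$, we have $g_d(\eps)=\Theta(1/\eps^{d})$.
\end{theorem}

More precisely, we prove the following.

\medskip\noindent
(i) For every $P$ and every $n$, some multiset of $n$ points has one-sided
error at most $c\,d^2n^{-1/d}$, where $c$ is an absolute constant
(Theorem~\ref{thm:upper}).

\medskip\noindent
(ii) For a suitable $P$, every probability measure supported on $n$ points has
one-sided error $\Omega_d(n^{-1/d})$ (Theorem~\ref{thm:lower}).

\medskip\noindent
By (ii) and Rubin's bounds, one-sided approximations are polynomially larger
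than weak nets, in the worst case, in every dimension $d\ge 2$.

\paragraph{Relative crossing numbers.}
Our starting point is an idea of Har-Peled and Sharir \cite{HS}. In their
spanning trees, the number of edges that a line may cross depends on a
\emph{weight} of the line, namely the number of points on its smaller side.
From these trees they obtain small relative $(p,\eps)$-approximations, whose
error on a range is proportional to the larger of its measure and a threshold
$p$. Ezra \cite{Ez} developed the idea further for systems with a polynomial
shatter function.

For convex sets there is no useful uniform crossing bound. If $P$ is the vertex
set of a large regular polygon, the convex hull of a uniformly random subset
separates any two given points of $P$ with probability $1/2$. However, this
hull almost always contains the center, whereas it contains each point of $P$
only half of the time. It therefore gains when mass is moved from $P$ to the
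center.

We show that such a gain is the only obstacle to a small crossing number.
Define the weight of a \emph{random} convex set as the amount by which it covers
its best point in $\RR^d$ more often than it covers an average point of $P$. We
construct a random partition of $P$ into $O(1/p^d)$ cells whose normalized
crossing number is proportional to the larger of this weight and $p$. From it
we obtain $O(1/p^d)$ points with a similar relative guarantee. By duality, a
constant fraction of the mass can then be placed on these points, at a loss of
only $p$, provided that the rest of the mass is moved appropriately. We repeat
this step on the remaining mass. As in the halving process used in \cite{HS},
the losses form a geometric series. The other ingredients are credited where
they appear.

Section~\ref{sec:weights} defines weights and lists the standard results that
we need. Section~\ref{sec:partition} constructs the partitions, and
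Section~\ref{sec:nets} turns them into point sets. Section~\ref{sec:approx}
proves both bounds of Theorem~\ref{thm:main} and gives two applications.
Section~\ref{sec:conclusions} lists some open problems.

\section{Random ranges and their weights}\label{sec:weights}

Fix $d\ge2$ and a probability measure $\mu$ on $\RR^d$ with finite support $P$.

\paragraph{Definitions.}
The \emph{ranges} are the members of the finite family
$\R=\{\conv S: S\subseteq P\}$, which includes the empty set. It is enough to
consider these sets, because every convex set $C$ contains the range
$\conv(C\cap P)$, which has the same $\mu$-measure.

\begin{defn}
A \emph{random range} is a probability distribution $\pi$ on $\R$. Its
\emph{coverage} and its \emph{gap} at a point $x\in\RR^d$ are
\[
   F_\pi(x)=\Pr_{C\sim\pi}[x\in C]
   \qquad\text{and}\qquad
   G_\pi(x)=\max_{y\in\RR^d}F_\pi(y)-F_\pi(x).
\]
Its \emph{weight} is $w_\pi=\int G_\pi\,d\mu$. The \emph{crossing distance}
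$\rho_\pi(x,y)$ is the probability that $C\sim\pi$ \emph{separates} $x$ and
$y$, that is, contains exactly one of them.
\end{defn}

The crossing distance satisfies the triangle inequality. For $p>0$, let $\Pi_p$
be the set of random ranges of weight at most $p$.

\begin{observation}\label{obs:basic}
(i) The set $\Pi_p$ is nonempty, compact and convex.

(ii) For every $\pi$ and $0\le t\le1$ there is a random range whose coverage,
gap, weight and crossing distance are $t$ times those of $\pi$.

(iii) For all $a,x\in\RR^d$, we have
$\rho_\pi(a,x)\le2\Pr_{C\sim\pi}[a\in C,\ x\notin C]+G_\pi(a)$.
\end{observation}

\begin{proof}
(i) Since $\R$ is finite, $w_\pi$ is the maximum of finitely many linear
functions of $\pi$. It vanishes when $\pi$ is concentrated on the empty set.

(ii) Draw from $\pi$ with probability $t$, and take the empty set otherwise.

(iii) We have
$\rho_\pi(a,x)=2\Pr[a\in C,\ x\notin C]+F_\pi(x)-F_\pi(a)$.
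\end{proof}

\paragraph{Standard tools.}
We use the theorems of Helly and Carath\'eodory, and the minimax theorem for a
bilinear function on two compact convex sets in finite dimension. We also use
the centerpoint theorem: for every finitely supported probability measure on
$\RR^d$ there is a point $q$, called a \emph{centerpoint}, such that each closed
halfspace containing $q$ has measure at least $1/(d+1)$; see \cite{Mat}.
Finally, we need the sharp $\eps$-approximation theorem, in its form for the
expected error.

\begin{theorem}[\cite{LLS,Tal}]\label{thm:vc}
Let $\mathcal S$ be a family of subsets of a finite set $Y$, of VC-dimension at
most $\delta$, where $\delta\ge1$. Let $y_1,\dots,y_N$ be independent samples
from a probability measure $\lambda$ on $Y$. Then, for an absolute constant
$c_0$,
\[
  \E\max_{S\in\mathcal S}
  \left|\frac{|\{i:y_i\in S\}|}{N}-\lambda(S)\right|
  \le c_0\sqrt{\delta/N}.
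\]
\end{theorem}

\section{Partitions with small relative crossing number}\label{sec:partition}

In this section and the next, fix $0<p\le1$ and put
\[
    M=(2e/p)^d .
\]
We first cluster $P$ with respect to a single random range. The following lemma
plays the role of the packing lemmas for bounded VC-dimension \cite{CW,Hau}. Its
proof combines the lexicographic minima of the standard proof of the fractional
Helly theorem (see \cite{Mat}) with the sampling argument of Clarkson \cite{Cla}
and of G\"artner and Welzl \cite{GW}.

\begin{lemma}\label{lem:cluster}
For every random range $\pi$ there is a map $T:P\to\RR^d$, taking at most $M$
values, such that
\[
    \int\rho_\pi(a,Ta)\,d\mu(a)\le2p+w_\pi .
\]
\end{lemma}

\begin{proof}
Put $m=\lceil d/p\rceil$, so that $d\le m\le2d/p$. Draw $C_1,\dots,C_{m+1}$
independently from $\pi$. For a set $I$ of indices, let $v(I)$ be the
lexicographically smallest point of the compact set
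$\conv P\cap\bigcap_{i\in I}C_i$, whenever this set is nonempty.

Every such $I$ has a subset $J$ with $|J|\le d$ and $v(J)=v(I)$. To see this,
let $L$ be the set of points of $\conv P$ that are lexicographically smaller
than $v(I)$. It is convex, and it has no point in $\bigcap_{i\in I}C_i$. By
Helly's theorem, some subfamily of at most $d+1$ of the sets $L$ and $C_i$,
$i\in I$, has empty intersection. This subfamily includes $L$, since the other
sets all contain $v(I)$. The indices of its other members form $J$. Note that
$v(I\setminus\{i\})=v(I)$ for every $i\notin J$.

For $a\in P$, define
\[
    Ta=v(\{i\le m:a\in C_i\}).
\]
The map $T$ takes at most $\sum_{j\le d}\binom mj\le(em/d)^d\le M$ values.

Fix $a$, and put $I=\{i\le m+1:a\in C_i\}$. If $a\in C_{m+1}$ and
$Ta\notin C_{m+1}$, then $v(I\setminus\{m+1\})\ne v(I)$. At most $d$ indices
$i$ satisfy $v(I\setminus\{i\})\ne v(I)$. By symmetry,
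\[
    \Pr[a\in C_{m+1},\ Ta\notin C_{m+1}]\le\frac d{m+1}\le p .
\]
Since $C_{m+1}$ is independent of $T$, Observation~\ref{obs:basic}(iii) gives
$\E\,\rho_\pi(a,Ta)\le2p+G_\pi(a)$. Integrate over $a$, and fix a choice of
$C_1,\dots,C_m$ for which the integral is at most its expectation.
\end{proof}

For a nonempty $\Delta\subseteq P$, let $\mu_\Delta$ denote $\mu$ conditioned
on $\Delta$. For a partition $\Part$ of $P$ into nonempty \emph{cells}, define
the (normalized) \emph{crossing number} of $\pi$ by
\[
   \cross(\Part,\pi)=\sum_{\Delta\in\Part}\mu(\Delta)
       \iint\rho_\pi(a,b)\,d\mu_\Delta(a)\,d\mu_\Delta(b).
\]

\begin{theorem}\label{thm:partition}
There is a random partition $\Part$ of $P$ into at most $M$ cells such that, for
every random range $\pi$,
\[
     \E\,\cross(\Part,\pi)\le6\max\{p,w_\pi\}.
\]
\end{theorem}

\begin{proof}
For $\pi\in\Pi_p$, partition $P$ into the fibers of the map $T$ of
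Lemma~\ref{lem:cluster}. Two points $a,b$ of one fiber satisfy
$\rho_\pi(a,b)\le\rho_\pi(a,Ta)+\rho_\pi(b,Tb)$, so the crossing number is at
most $6p$. There are finitely many partitions, the crossing number is linear in
$\pi$, and $\Pi_p$ is compact and convex. The minimax theorem therefore gives a
single distribution on partitions into at most $M$ cells that satisfies the
bound for all $\pi\in\Pi_p$. For $w_\pi>p$, apply
Observation~\ref{obs:basic}(ii) with $t=p/w_\pi$.
\end{proof}

\section{Relative nets}\label{sec:nets}

\begin{defn}
A nonempty finite set $Q\subset\RR^d$ is a \emph{relative $(p,K)$-net} for
$\mu$ if, for every random range $\pi$,
\[
     \min_{q\in Q}G_\pi(q)\le K\max\{p,w_\pi\}.
\]
\end{defn}

The set $P$ itself is such a net, with $K=1$. We want one of size $O_d(M)$. In
general it must use points outside $P$. Indeed, if $P$ is in convex position and
$Q\subsetneq P$, then the fixed range $\conv(P\setminus Q)$ has weight $\mu(Q)$
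and has gap $1$ at every point of $Q$. We use centerpoints, as is common in
constructions of weak nets \cite{MW}.

\paragraph{Construction.}
A \emph{random cell} is obtained by drawing $\Part$ as in
Theorem~\ref{thm:partition}, and then choosing $\Delta\in\Part$ with probability
$\mu(\Delta)$. Draw a sequence $\omega=(\Delta_1,\dots,\Delta_N)$ of independent
random cells, using a fresh partition each time. Let $Q_\omega$ consist of one
centerpoint of each $\mu_{\Delta_i}$.

For the analysis we also draw, given $\omega$, independent points
$a_i,b_i\sim\mu_{\Delta_i}$, for $i=1,\dots,N$. The pairs $(a_i,b_i)$ are
independent and identically distributed, and each $a_i$ and each $b_i$ has
distribution $\mu$. By Theorem~\ref{thm:partition},
\begin{equation}\label{eq:pair}
     \E\,\rho_\pi(a_i,b_i)\le6p
     \qquad\text{for every fixed }\pi\in\Pi_p .
\end{equation}
The difficulty is that we must handle a random range that is chosen after
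$\omega$.

\subsection{Three properties of the cells}

The first lemma gives a condition under which the centerpoint of a cell has a
small gap.

\begin{lemma}\label{lem:center}
Let $\pi$ be a random range and let $t>0$. Call a pair $(a,b)$ \emph{bad} if
$G_\pi(a)>t$ or $\rho_\pi(a,b)>t$. Suppose that two independent samples from
$\mu_\Delta$ form a bad pair with probability at most $\frac1{2(d+1)}$. Then
every centerpoint $q$ of $\mu_\Delta$ satisfies $G_\pi(q)\le(2d+3)t$.
\end{lemma}

\begin{proof}
Fix $a\in\Delta$ such that $(a,b)$ is bad with probability at most
$\frac1{2(d+1)}$ over $b\sim\mu_\Delta$. Then $G_\pi(a)\le t$, and the set
$B=\{b\in\Delta:\rho_\pi(a,b)\le t\}$ satisfies
$\mu_\Delta(B)\ge1-\frac1{2(d+1)}$.

A range $C$ that misses $q$ is disjoint from some closed halfspace containing
$q$. For such a range,
\[
   \mu_\Delta(B\setminus C)\ge\frac1{d+1}-\frac1{2(d+1)}=\frac1{2(d+1)}.
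\]
Hence, for $C\sim\pi$,
\[
   \frac{\Pr[a\in C,\ q\notin C]}{2(d+1)}
   \le\E\bigl[\mathbf 1_C(a)\,\mu_\Delta(B\setminus C)\bigr]
   \le\int_B\rho_\pi(a,b)\,d\mu_\Delta(b)\le t .
\]
Thus $F_\pi(q)\ge F_\pi(a)-2(d+1)t$, which proves the lemma.
\end{proof}

The second lemma says that the sampled cells cover $P$ almost evenly.

\begin{lemma}\label{lem:even}
Let $f_\omega:P\to[0,1]$ depend on $\omega$ in an arbitrary way. Then
\[
   \E\,\frac1N\sum_{i=1}^Nf_\omega(a_i)
   \le\E\int f_\omega\,d\mu+\sqrt{M/N},
\]
and the same holds with $b_i$ in place of $a_i$.
\end{lemma}

\begin{proof}
The density of $\mu_\Delta$ with respect to $\mu$ is
$h_\Delta=\mathbf 1_\Delta/\mu(\Delta)$. A random cell satisfies
$\E\,h_\Delta(a)=1$ for each $a\in P$, and
$\E\int h_\Delta^2\,d\mu=\E[1/\mu(\Delta)]=\E|\Part|\le M$. By independence,
the average $h=\frac1N\sum_ih_{\Delta_i}$ satisfies
$\E\int(h-1)^2d\mu\le M/N$. The left-hand side in the lemma equals
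$\E\int f_\omega h\,d\mu$, which is at most
$\E\int f_\omega\,d\mu+\E\int|h-1|\,d\mu$. The Cauchy--Schwarz inequality
completes the proof.
\end{proof}

The third lemma controls the distances within the cells, for all random ranges
at once, after the points have been mapped to a fixed small set. For an integer
$s\ge1$, define the \emph{truncated distance}
\[
    \psi_\pi(x,y)=1-(1-\rho_\pi(x,y))^s .
\]
This is the probability that at least one of $s$ independent ranges drawn from
$\pi$ separates $x$ and $y$. It satisfies the triangle inequality, and
\begin{equation}\label{eq:psi}
   \psi_\pi\le\min\{1,s\rho_\pi\},
   \qquad\qquad
   \psi_\pi(x,y)\ge\tfrac12\ \text{ whenever }\rho_\pi(x,y)>1/s .
\end{equation}

\begin{lemma}\label{lem:forest}
Let $T:P\to\RR^d$ be a fixed map with at most $M$ values, and let $\lambda$ be
the distribution of $(Ta_1,Tb_1)$. Then
\[
   \E\,\sup_\pi\left(\frac1N\sum_{i=1}^N\psi_\pi(Ta_i,Tb_i)
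        -\int\psi_\pi\,d\lambda\right)\le c_0\sqrt{M/N},
\]
where the supremum is over all random ranges.
\end{lemma}

\begin{proof}
Put $V=T(P)$. For each equivalence relation on $V$, take the set of pairs in
$V\times V$ whose two members are inequivalent, and let $\mathcal S$ be the
family of these sets.

The VC-dimension of $\mathcal S$ is at most $M$, by a familiar spanning forest
argument. Any $|V|$ pairs, viewed as the edges of a multigraph on $V$, contain a
cycle, possibly of length $1$ or $2$. By transitivity, no member of
$\mathcal S$ contains exactly one edge of a cycle. So these pairs are not
shattered.

Given $s$ ranges, call two points of $V$ equivalent if none of the ranges
separates them. Drawing the ranges from $\pi$ shows that $\psi_\pi$, restricted
to $V\times V$, is a convex combination of indicator functions of members of
$\mathcal S$. The supremum in the lemma is therefore at most the largest
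sampling error of a member of $\mathcal S$. Now apply Theorem~\ref{thm:vc} to
the independent pairs $(Ta_i,Tb_i)$.
\end{proof}

\subsection{The size of a relative net}

From now on, put $K=600(d+1)(d+2)$.

\begin{theorem}\label{thm:net}
There is an absolute constant $c_1\ge1$ such that, for every $0<p\le1$, the
measure $\mu$ has a relative $(p,K)$-net of size at most $(c_1/p)^d$.
\end{theorem}

\begin{proof}
Set
\[
   s=\left\lfloor\frac1{148(d+1)p}\right\rfloor,\qquad
   N=\left\lceil16(d+1)^2(2c_0+5)^2M\right\rceil,\qquad
   \xi=\sqrt{M/N}.
\]
Since $(d+1)^2\le4^d$, we have $N\le(c_1/p)^d$ for an absolute constant $c_1$.
If $s=0$ then $Kp>1$, and any single point is a relative $(p,K)$-net. So assume
that $s\ge1$. Then $1/s\le296(d+1)p$, and hence $(2d+3)/s\le Kp$.

Suppose that none of the sets $Q_\omega$ is a relative $(p,K)$-net. By
Observation~\ref{obs:basic}(ii), for each of the finitely many possible
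$\omega$ we can choose $\pi_\omega\in\Pi_p$ whose gap exceeds $Kp$ at every
point of $Q_\omega$. Write $G_\omega$, $\rho_\omega$ and $\psi_\omega$ for the
functions associated with $\pi_\omega$.

Apply Lemma~\ref{lem:center} with $t=1/s$. Given $\omega$, each pair
$(a_i,b_i)$ must be bad for $\pi_\omega$ with probability greater than
$\frac1{2(d+1)}$. By \eqref{eq:psi}, it follows that
\begin{equation}\label{eq:bad}
   \frac1{2(d+1)}<
   \E\,\frac1N\sum_{i=1}^N\min\{1,sG_\omega(a_i)\}
   +2\,\E\,\frac1N\sum_{i=1}^N\psi_\omega(a_i,b_i).
\end{equation}
Since $\int G_\omega\,d\mu\le p$, Lemma~\ref{lem:even} bounds the first
expectation by $sp+\xi$.

To bound the second expectation, consider the average random range
$\bar\pi=\E\,\pi_\omega$. It belongs to $\Pi_p$, by convexity, and
$\rho_{\bar\pi}(x,y)=\E\,\rho_\omega(x,y)$ for all fixed $x,y$. Apply
Lemma~\ref{lem:cluster} to $\bar\pi$. This gives a map $T$ with at most $M$
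values and
\begin{equation}\label{eq:T}
    \int\rho_{\bar\pi}(a,Ta)\,d\mu(a)\le3p .
\end{equation}
The essential point is that $\bar\pi$ and $T$ do not depend on the outcome
$\omega$. We have
\[
   \psi_\omega(a_i,b_i)\le
   \psi_\omega(a_i,Ta_i)+\psi_\omega(Ta_i,Tb_i)+\psi_\omega(b_i,Tb_i).
\]
Lemma~\ref{lem:even}, with $f_\omega(a)=\psi_\omega(a,Ta)$, together with
\eqref{eq:psi} and \eqref{eq:T}, gives
\[
   \E\,\frac1N\sum_i\psi_\omega(a_i,Ta_i)
   \le s\int\rho_{\bar\pi}(a,Ta)\,d\mu(a)+\xi\le3sp+\xi,
\]
and likewise for the points $b_i$. For the middle term,
Lemma~\ref{lem:forest} gives
\[
   \E\,\frac1N\sum_i\psi_\omega(Ta_i,Tb_i)
   \le\E\int\psi_\omega\,d\lambda+c_0\xi
   \le s\int\rho_{\bar\pi}\,d\lambda+c_0\xi .
\]
By \eqref{eq:pair} and \eqref{eq:T},
\[
   \int\rho_{\bar\pi}\,d\lambda
   \le\E\bigl[\rho_{\bar\pi}(Ta_1,a_1)+\rho_{\bar\pi}(a_1,b_1)
        +\rho_{\bar\pi}(b_1,Tb_1)\bigr]\le12p .
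\]
Altogether, the right-hand side of \eqref{eq:bad} is at most
\[
   sp+\xi+2\bigl(18sp+(c_0+2)\xi\bigr)
   =37sp+(2c_0+5)\xi\le\frac1{4(d+1)}+\frac1{4(d+1)},
\]
by the choice of $s$ and $N$. This contradicts \eqref{eq:bad}.
\end{proof}

\section{One-sided approximations for convex sets}\label{sec:approx}

\subsection{From relative nets to approximations}

We first pass from random ranges back to individual convex sets. The use of
linear programming duality for this purpose goes back to Alon and
Kleitman~\cite{AK}.

\begin{lemma}\label{lem:split}
For every $0<p\le1$ there are finitely supported probability measures $\alpha$
and $\beta$ on $\RR^d$, with $\alpha$ supported on at most $(c_1/p)^d$ points,
such that every convex set $C$ satisfies
\[
    \mu(C)\le\frac1K\,\alpha(C)+\Bigl(1-\frac1K\Bigr)\beta(C)+p .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the net of Theorem~\ref{thm:net}. Classify the points of $\RR^d$ by
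the ranges that contain them, and let $X$ be a finite set with one point from
each class. For any random range $\pi$, choose $x\in X$ ma\-xi\-mi\-zing
$F_\pi$. Some $q\in Q$ satisfies
\[
    F_\pi(x)-F_\pi(q)\le K\Bigl(p+F_\pi(x)-\int F_\pi\,d\mu\Bigr).
\]
After division by $K$, this reads
\[
    \E_{C\sim\pi}\Bigl[\mu(C)-\frac1K\mathbf 1_C(q)
       -\Bigl(1-\frac1K\Bigr)\mathbf 1_C(x)\Bigr]\le p .
\]
By the minimax theorem, there is a distribution on the pairs
$(q,x)\in Q\times X$ under which the expression in brackets has expectation at
most $p$ for every $C\in\R$. Let $\alpha$ and $\beta$ be its marginals. For a
general convex set $C$, apply the inequality to $\conv(C\cap P)$.
\end{proof}

We have no useful bound on the size of the support of $\beta$. None is needed,
because Lemma~\ref{lem:split} applies to every finitely supported probability
measure, and so it can be iterated.

\begin{lemma}\label{lem:peel}
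Let $n\ge2K$ be an integer, and put $k=\lfloor n/(2K)\rfloor$. There are a
multiset $A$ of $k$ points and a finitely supported probability measure $\mu'$
such that every convex set $C$ satisfies
\[
     n\mu(C)\le|A\cap C|+(n-k)\mu'(C)+c_2n^{1-1/d}.
\]
Here $c_2=c_1\sup_{d\ge2}(4K)^{1/d}$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $p=c_1k^{-1/d}$. Since $k\ge n/(4K)$, we have $np\le c_2n^{1-1/d}$. If
$p>1$, any choice of $A$ and $\mu'$ will do. Otherwise, take $\alpha$ and
$\beta$ from Lemma~\ref{lem:split}, and let
\[
    \sigma=\frac nK\,\alpha+n\Bigl(1-\frac1K\Bigr)\beta .
\]
This measure has total mass $n$, and $n\mu(C)\le\sigma(C)+np$ for every convex
$C$. Since $\alpha$ is supported on at most $k$ points,
\[
     \sum_q\Bigl\lfloor\frac nK\,\alpha(\{q\})\Bigr\rfloor\ge\frac nK-k\ge k .
\]
We can therefore remove $k$ unit point masses from $\sigma$ and keep it
nonnegative. These points form $A$, and what remains is $(n-k)\mu'$.
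\end{proof}

\begin{theorem}\label{thm:upper}
There is an absolute constant $c$ with the following property. For every
$d\ge2$, every finitely supported probability measure $\mu$ on $\RR^d$, and
every integer $n\ge1$, there is a multiset $A$ of $n$ points such that
\[
     \overline A(C)\ge\mu(C)-c\,d^2n^{-1/d}
     \qquad\text{for every convex set }C.
\]
In particular, $g_d(\eps)\le\lceil(c\,d^2/\eps)^d\rceil$.
\end{theorem}

\begin{proof}
Put $n_0=n$ and $\mu_0=\mu$. While $n_j\ge2K$, apply Lemma~\ref{lem:peel} to
$n_j$ and $\mu_j$. This gives a multiset $A_j$ and a measure $\mu_{j+1}$, and we
set
\[
    n_{j+1}=n_j-|A_j|\le\Bigl(1-\frac1{4K}\Bigr)n_j .
\]
Let $\ell$ be the first index with $n_\ell<2K$, and let $A_\ell$ consist of
$n_\ell$ arbitrary points. Note that
$n_\ell\mu_\ell(C)\le n_\ell\le c_2n_\ell^{1-1/d}$.

The multiset union $A$ of $A_0,\dots,A_\ell$ has exactly $n$ points. Summing the
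inequalities for all the steps, and using $1-1/d\ge1/2$, we obtain
\begin{align*}
   n\mu(C)-|A\cap C|
   &\le c_2\sum_{j=0}^{\ell}n_j^{1-1/d}\\
   &\le c_2n^{1-1/d}\sum_{j\ge0}\Bigl(1-\frac1{4K}\Bigr)^{j/2}
   \le8Kc_2\,n^{1-1/d}.
\end{align*}
The theorem follows, since $K=O(d^2)$.
\end{proof}

\subsection{A matching lower bound}

We use a grid with exponentially growing coordinates, a simple relative of the
stretched grid of \cite{BMN}. As in Schmidt's lower bound for the discrepancy of
convex sets \cite{Sch}, we exploit the freedom to keep or discard many boundary
pieces independently. An average over translations makes the error have the
required sign.

\begin{theorem}\label{thm:lower}
Let $d\ge2$, and put $\kappa_d=1/(2^{d+1}(d-1)!)$. For every integer $m\ge1$
there is a set $P$ of $m^d$ points in $\RR^d$ with the following property. For
every probability measure $\nu$ supported on at most $m^d/2$ points of $\RR^d$,
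some convex set $C$ satisfies
\[
     \overline P(C)-\nu(C)\ge\frac{\kappa_d}{m}.
\]
\end{theorem}

\begin{proof}
Put $\Gamma=\{1,\dots,m\}^d$ and $B=d+2$. Let
$\phi(z)=(B^{z_1},\dots,B^{z_d})$ and $P=\phi(\Gamma)$. For a point
$q\in[B,B^m]^d$, define $r(q)\in\Gamma$ by $r(q)_i=\lceil\log_Bq_i\rceil$. Let
$\nu'$ be the image under $r$ of the restriction of $\nu$ to $[B,B^m]^d$, and
let $Z$ be the support of $\nu'$. Then $\nu'(\Gamma)\le1$ and $|Z|\le m^d/2$.

Inequalities between vectors are meant coordinatewise. For
$x\in\{1,\dots,2m\}^d$, put
\[
  S_x=\{z\in\Gamma: z\le x,\ \|x-z\|_1<m\}\ \cup\
      \{z\in\Gamma\setminus Z: z\le x,\ \|x-z\|_1=m\},
\]
and let $C_x=\conv\phi(S_x)$.

We claim that $q\in C_x$ implies $r(q)\in S_x$. Clearly $r(q)\le x$. By
Carath\'eodory's theorem, $q$ is a convex combination in which some $\phi(z)$,
with $z\in S_x$, has coefficient at least $1/(d+1)$. All coordinates are
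positive, so
\[
    B^{z_i}\le(d+1)q_i<B^{r(q)_i+1}\qquad\text{for each }i.
\]
Thus $z\le r(q)\le x$. Either $r(q)=z$, or $\|x-r(q)\|_1<\|x-z\|_1\le m$. In
both cases $r(q)\in S_x$, as claimed. Consequently, $\nu(C_x)\le\nu'(S_x)$.

Let $I$ and $J$ be the numbers of nonnegative integer vectors $y$ with
$\|y\|_1<m$ and with $\|y\|_1=m$, respectively. Each point of $Z$ lies in
exactly $I$ of the sets $S_x$, and each point of $\Gamma\setminus Z$ lies in
exactly $I+J$ of them. Hence
\[
    \sum_x\bigl(\overline P(C_x)-\nu(C_x)\bigr)
    \ge\Bigl(I+\frac J2\Bigr)-I=\frac J2 .
\]
The sum has $(2m)^d$ terms, and $J=\binom{m+d-1}{d-1}\ge m^{d-1}/(d-1)!$. So
one of the terms is at least $\kappa_d/m$.
\end{proof}

For $\eps\le\kappa_d/2$, take $m=\lfloor\kappa_d/(2\eps)\rfloor$. Then
$g_d(\eps)>m^d/2=\Omega_d(1/\eps^d)$. Together with Theorem~\ref{thm:upper},
this proves Theorem~\ref{thm:main}.

\subsection{Two applications}

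A function is \emph{quasi-concave} if all of its superlevel sets are convex.

\begin{corollary}
For every finitely supported probability measure $\mu$ on $\RR^d$, $d\ge2$, and
every $0<\eps<1$, there is a multiset $A$ of $O_d(1/\eps^d)$ points such that
every quasi-concave $f:\RR^d\to[0,1]$ satisfies
\[
    \frac1{|A|}\sum_{a\in A}f(a)\ge\int f\,d\mu-\eps .
\]
\end{corollary}

\begin{proof}
Take $A$ from Theorem~\ref{thm:upper}, apply its guarantee to the sets
$\{f\ge t\}$, and integrate over $0\le t\le1$.
\end{proof}

Next, let $\mathcal F$ be a nonempty finite family of nonempty convex sets in
$\RR^d$, $d\ge2$. Let $\tau^*$ be its fractional piercing number, that is, the
least total mass of a finitely supported measure that gives mass at least $1$
to each member. Let $\tau_b$ be the least size of a multiset that has at least
$b$ points in each member. Clearly $\tau_b\ge b\tau^*$. This is nearly an
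equality as soon as $b$ exceeds a polynomial in $\tau^*$, however large
$\mathcal F$ is.

\begin{corollary}
If $0<\gamma\le1$ and $b\ge(2c\,d^2/\gamma)^d(\tau^*)^{d-1}$, then
$\tau_b\le\lceil(1+\gamma)b\tau^*\rceil$.
\end{corollary}

\begin{proof}
Take a finitely supported probability measure $\mu$ with $\mu(C)\ge1/\tau^*$ for
all $C\in\mathcal F$. Apply Theorem~\ref{thm:upper} with
$n=\lceil(1+\gamma)b\tau^*\rceil$. The error $c\,d^2n^{-1/d}$ is at most
$\gamma/(2\tau^*)$. Each member of $\mathcal F$ thus contains at least
$(1-\gamma/2)(1+\gamma)b\ge b$ points of $A$.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

Although convex sets have infinite VC-dimension, they admit partitions with
small relative crossing number, once the weight is assigned to a random convex
set. This led to the tight bound $\Theta(1/\eps^d)$ for one-sided
$\eps$-approximations.

Several questions remain. Our proof applies the minimax theorem to exponentially
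large games, and does not give an efficient construction. The constants in
Theorems~\ref{thm:upper} and~\ref{thm:lower} are far apart as functions of $d$.
Finally, following \cite{HS}, one may ask for a one-sided \emph{relative}
$(p,\eps)$-approximation, in which a convex set $C$ may lose at most
$\eps\max\{p,\overline P(C)\}$. Theorem~\ref{thm:upper} gives one of size
$O_d(1/(\eps p)^d)$. We do not know the correct dependence on $p$; for
$\eps=1/2$, such an approximation is already a weak $p$-net.

\end{document}
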